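\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setenumerate[1]{label=(\alph*)}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{para}[theorem]{}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\sira}{\xrightarrow{\sim}}

\begin{document}
\title[Families of spheres]{Smith theory for decompositions of manifolds into spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study proper maps on manifolds all of whose fibers have the mod~$2$ cohomology of the $n$-sphere, $n\geq1$. No local triviality is assumed. We show that the theorems of Smith theory hold for such maps. It follows that no Euclidean space has an upper semicontinuous decomposition into $n$-spheres, and that $S^N$ has one if and only if $n+1$ divides $N+1$. This answers questions of Daverman in the case of spherical elements.
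\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A decomposition of a manifold into compact sets is called upper semicontinuous if its quotient map is proper. For which $n$ and $N$ can $S^N$ or $\R^N$ be decomposed in this way into $n$-spheres? This is asked in Daverman's problem list \cite{Da}, along with the same question for other closed $n$-manifolds. For $\R^N$, locally trivial decompositions were excluded by Borel and Serre \cite{BS}. In general, however, nearby elements may wind around a given one with any degree, or shrink to one of its points. A structure theory is available in codimension at most two \cite{Da85,CD,DW85}, and for elements that are highly connected in relation to the codimension \cite{DW87,Sn}. For circles these results concern manifolds of dimension at most three. We know of no earlier answer in arbitrary codimension, even for circles.

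Here we answer the question for spheres in all dimensions. We view a proper map as a continuous family of spaces, as Schn\"urer and Soergel \cite{SS} do for a separated locally proper map over any base, and statements about the family are proved by base change to its fibers. We define families of spheres in \ref{d:family} and attach to each of them in \ref{d:regular} a singular set, over which the cohomology of the fibers is not locally constant.

Our two structural results say that the preimage of the singular set behaves like the fixed point set of a group action. It fits into a Smith sequence by \ref{t:detached} and \ref{p:smith}. By \ref{t:duality} it again satisfies Poincar\'e duality over the base, in a smaller dimension. Since it is again a family of spheres, we can argue by induction. This has the following three applications, in which $n\geq1$ and the nonexistence statements only require the elements to have the mod~$2$ \v Cech cohomology of $S^n$.

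\medskip
\noindent\emph{Euclidean spaces.}
No contractible manifold without boundary has an upper semicontinuous decomposition into $n$-spheres, see \ref{c:euclid}. In particular there is no proper map on any $\R^N$ all of whose fibers are circles. Properness is essential, since Vogt \cite{Vo} has foliated $\R^3$ by circles.

\medskip
\noindent\emph{Spheres.}
The sphere $S^N$ has an upper semicontinuous decomposition into $n$-spheres if and only if $n+1$ divides $N+1$, see \ref{t:spheres}.

\medskip
\noindent\emph{Euler characteristics.}
Daverman \cite{Da} also asks whether a closed manifold that decomposes into closed manifolds of odd dimension $n$ has Euler characteristic zero. By \ref{c:euler} this is so if the elements are spheres, and hence always for $n=1$.

\medskip
The questions of \cite{Da} on tori and on arbitrary closed manifolds are not settled here. Our counting arguments are those of Smith and Floyd, see \cite{Bo}. Conner and Dyer \cite{CoD} applied them to sphere bundles whose singular fibers are points. Dimension estimates like \ref{p:dim} are due to Dydak and Walsh \cite{DyW}. Our spaces are locally compact, so the classical case of the theorems in \cite{SS} suffices. What is new is that duality alone produces the Smith sequence, and that duality passes to the singular set.

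\section{Families of spheres}

\begin{para}
All spaces are locally compact, separable and metrizable, and manifolds have no boundary. We fix $n\geq1$ and use sheaf cohomology with coefficients in the field $\F$ with two elements. Homology means Borel--Moore homology, so $H_i(Y)$ is the dual of $H^i_c(Y)$. Given a sheaf $\mathcal F$ and a locally closed set $S$, we write $\mathcal F_S$ for the restriction to $S$ extended by zero. The standard facts we use are collected in Section~\ref{s:reminders}.
\end{para}

\begin{definition}\label{d:family}
A \textbf{family of spheres} is a proper map $\pi\colon X\to B$ such that $X$ has finite cohomological dimension and every fiber has the cohomology of $S^n$. For $S\subset B$ we put $X_S:=\pi^{-1}(S)$.
\end{definition}

\begin{para}
The quotient map of an upper semicontinuous decomposition of a manifold into $n$-spheres is a family of spheres. So is the restriction of a family of spheres to a locally closed subset of the base. From now on $\pi\colon X\to B$ denotes a family of spheres.
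\end{para}

\begin{para}\label{generators}
Put $\cA:=\mathrm R\pi_*\F_X$ and $\cR:=\mathrm R^n\pi_*\F_X$. Proper base change \ref{r:bc} shows that all stalks of $\cR$ are one-dimensional and that there is a triangle
\begin{equation}\label{e:triangle}
\F_B\to\cA\to\cR[-n]\to\F_B[1].
\end{equation}
A class $u\in H^n(X_S)$ defines a section of $\cR$ over $S$. Its support $|u|$ is closed in $S$ and consists of the points on whose fiber $u$ is nonzero. A \textbf{generator at} $b$ is a class $u\in H^n(X_W)$, for an open neighborhood $W$ of $b$, with $b\in|u|$. By \ref{r:bc} every point has a generator.
\end{para}

\begin{lemma}[\textbf{Leray--Hirsch}]\label{l:LH}
Let $S\subset B$ be locally closed and let $u\in H^n(X_S)$ satisfy $|u|=S$. Then $(\eta,\theta)\mapsto\pi^*\eta+u\,\pi^*\theta$ is an isomorphism
\[H^i_c(S)\oplus H^{i-n}_c(S)\sira H^i_c(X_S).\]
Moreover, $B$ is a countable union of compact sets $S$ admitting such a class $u$.
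\end{lemma}

\begin{proof}
The morphism $(1,u)\colon\F\oplus\F[-n]\to\cA|_S$ is an isomorphism on stalks, and the first claim follows by \ref{r:bc}. For the second, let $K$ run through the closures of a countable base of relatively compact open sets. The groups $H^n(X_K)$ are countable because $X_K$ is compact and metrizable. The supports of their elements cover $B$.
\end{proof}

\begin{definition}\label{d:regular}
A point is \textbf{regular} if it has a generator whose support is a neighborhood of the point, and \textbf{singular} otherwise. We write $U$ for the set of regular points, $C:=B\setminus U$ for the \textbf{singular set}, and $F:=X_C$.
\end{definition}

\begin{para}\label{dense}
The set $U$ is open, and it is dense by \ref{l:LH} and Baire's theorem. The sheaf $\cR|_U$ is locally constant with stalk $\F$, hence constant. Over $U$ the last arrow of \eqref{e:triangle} is therefore a class $e\in H^{n+1}(U)$. For open $V\subset U$ we obtain the $H^*(V)$-linear Gysin sequence
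\begin{equation}\label{e:gysin}
H^{q-n-1}(V)\xrightarrow{e}H^q(V)\to H^q(X_V)\to H^{q-n}(V)\xrightarrow{e}H^{q+1}(V).
\end{equation}
\end{para}

\begin{definition}
An open set $V\subset B$ is \textbf{detached} if every point of $B\setminus V$ has a generator whose support does not meet $V$.
\end{definition}

\begin{para}\label{split}
If $V$ is detached, then $\cR_V$ is a direct summand of $\cR$. Indeed, the sections vanishing on $V$ form a subsheaf whose stalks are zero on $V$ and equal to those of $\cR$ elsewhere.
\end{para}

\section{Classes of top degree}

\begin{para}
The \textbf{local homology} of the family at $b\in B$ is
\[H_i(X|b):=\varinjlim_{W\ni b}H_i(X_W),\]
where $W$ runs through the open neighborhoods of $b$. The support $|s|$ of $s\in H_i(X_W)$ is the set of points at which $s$ has nonzero germ. It is closed in $W$. We say that $\pi$ has \textbf{homological dimension} $\leq d$ if $H_i(X|b)=0$ for all $i>d$ and all $b$.
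\end{para}

\begin{proposition}\label{p:dim}
Let $\pi$ have homological dimension $\leq d$. Then:
\begin{enumerate}
\item $W\mapsto H_d(X_W)$ is a sheaf on $B$.
\item $H^i_c(X_S)=0$ for $i>d$ and all locally closed $S\subset B$.
\item $B$ has cohomological dimension $\leq d-n$.
\item $H^d_c(X_W)\sira H^{d-n}_c(W;\cR)$, naturally in open sets $W\subset B$.
\end{enumerate}
\end{proposition}

\begin{proof}
The complex $\cD$ of \ref{r:duality} has no cohomology sheaves in degrees below $-d$. This gives (a), and (b) for open sets. The exact sequence of a closed subset of an open set gives (b) in general. Applying \ref{l:LH} to the open subsets of the compact sets found there, we see that these compact sets have cohomological dimension $\leq d-n$. So (c) follows from the sum theorem \ref{r:dim}. Finally $H^d_c(W)=H^{d+1}_c(W)=0$ by (c), and (d) follows from \eqref{e:triangle}.
\end{proof}

\begin{lemma}[\textbf{Extension of top classes}]\label{l:extend}
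Let $\pi$ have homological dimension $\leq d$, let $V\subset B$ be detached, and let $s\in H_d(X_V)$ have support $V$. Then $s$ extends to a class in $H_d(X)$ with support $\overline V$.
\end{lemma}

\begin{proof}
By \ref{p:dim}(d) we may view $s$ as a linear form on $H^{d-n}_c(B;\cR_V)$. Composing with the projection $\cR\to\cR_V$ of \ref{split} gives an extension. It vanishes over every open set $W$ disjoint from $V$, because $\cR_W\to\cR\to\cR_V$ is zero. Its support is closed and contains $V$, so it equals $\overline V$.
\end{proof}

\begin{lemma}\label{l:cap}
Let $\pi$ have homological dimension $\leq d$. If $s\in H_d(X_W)$ and $u\in H^n(X_W)$ satisfy $|s|\subset|u|$, then $|u\cap s|=|s|$.
\end{lemma}

\begin{proof}
Since we may shrink $W$, it suffices to show that $s\neq0$ implies $u\cap s\neq0$. Put $S:=|s|$. By \ref{p:dim}(a) the class $s$ vanishes over $W\setminus S$. Hence it comes from a nonzero linear form on $H^d_c(X_S)$. This space equals $u\,\pi^*H^{d-n}_c(S)$ by \ref{l:LH} and \ref{p:dim}(c). The restriction $H^{d-n}_c(W)\to H^{d-n}_c(S)$ is surjective, again by \ref{p:dim}(c). So there is $\theta\in H^{d-n}_c(W)$ with
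$\langle\pi^*\theta,u\cap s\rangle=\langle u\,\pi^*\theta,s\rangle\neq0$.
\end{proof}

\section{The Smith sequence}

\begin{definition}
A family of spheres is a \textbf{Poincar\'e family of dimension} $N$ if there is a class $[X]\in H_N(X)$ such that, for every $b\in B$ and a generator $u$ at $b$, the germs of $[X]$ and $u\cap[X]$ form a basis of $H_*(X|b)$.
\end{definition}

\begin{para}\label{PD}
The condition says that the morphism $\cA\to\cD[-N]$ defined by $[X]$ in \ref{r:duality} is an isomorphism on stalks, hence an isomorphism. It holds whenever $X$ is an $N$-manifold. For a Poincar\'e family and open $W\subset B$ we obtain $H^*(X_W)$-linear isomorphisms
\[H^q(X_W)\sira H_{N-q}(X_W),\qquad H^q(X_W,X_{U\cap W})\sira H_{N-q}(F_W),\]
where $F_W:=F\cap X_W$.
\end{para}

\begin{theorem}[\textbf{Vanishing of winding numbers}]\label{t:detached}
The regular set of a Poincar\'e family is detached.
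\end{theorem}

\begin{para}
In other words, all regular fibers close to a singular fiber wind around it an even number of times. This fails without duality, see \ref{telescope}.
\end{para}

\begin{proof}
Let $u\in H^n(X_W)$ be a generator at $c\in C$ and put $V:=W\setminus|u|$. This set is detached in $W$, since $u$ is a generator at every point of $|u|$. By \ref{l:extend} the restriction of $[X]$ over $V$ extends to a class in $H_N(X_W)$ whose support is the closure $W'$ of $V$ in $W$. By \ref{PD} this class is the product of $[X]$ with a locally constant function on $W$. Hence $W'$ is open.

The point $c$ is singular and therefore lies in $W'$. As $\cR|_U$ is constant, the set $|u|\cap U\cap W'$ is open. It misses the dense subset $V$ of $W'$, so it is empty. The restriction of $u$ over $W'$ is the required generator.
\end{proof}

\begin{proposition}[\textbf{Smith sequence}]\label{p:smith}
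For a Poincar\'e family there are exact sequences
\[H^i_c(U\cap W)\xrightarrow{\pi^*}H^i_c(X_W)\to H^{i-n}_c(U\cap W)\oplus H^i_c(F_W)\to H^{i+1}_c(U\cap W),\]
which form a long exact sequence natural in open sets $W\subset B$. The map to $H^i_c(F_W)$ is the restriction.
\end{proposition}

\begin{proof}
By \ref{t:detached}, \ref{split} and \ref{dense} we have a morphism $\cA\to\cR[-n]\to\F_U[-n]$. Together with the restriction it gives $\cA\to\F_U[-n]\oplus\cA_C$. The composition with $\F_U\to\F_B\to\cA$ is zero, so this morphism factors through the cone of $\F_U\to\cA$. The stalk of the cone is $\cR_b[-n]$ at $b\in U$ and $\cA_c$ at $c\in C$. Thus the factorization is an isomorphism on stalks, and we get a triangle
\[\F_U\to\cA\to\F_U[-n]\oplus\cA_C\to\F_U[1].\]
Now take cohomology with compact supports over $W$.
\end{proof}

\section{Duality on the singular set}

\begin{theorem}[\textbf{The singular set is a Poincar\'e family}]\label{t:duality}
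Let $\pi$ be a Poincar\'e family of dimension $N$. Then $C$ is a finite disjoint union of closed sets, over each of which $\pi$ restricts to a Poincar\'e family of some dimension $N'<N$. If $n\geq2$, then $n+1$ divides $N-N'$.
\end{theorem}

\begin{para}
The last assertion fails for $n=1$, as the decomposition of the open M\"obius band into circles shows. The proof occupies this section, throughout which $\pi$ is a Poincar\'e family of dimension $N$.
\end{para}

\begin{para}\label{short}
Dualizing \ref{p:smith} gives a long exact sequence
\[H_{i+1}(U\cap W)\xrightarrow{\partial}H_{i-n}(U\cap W)\oplus H_i(F_W)\to H_i(X_W)\xrightarrow{p}H_i(U\cap W).\]
We have $p[X]=0$ by \ref{p:dim}(c). Generators $u\in H^n(X_W)$ at singular points will always be chosen with $|u|\subset C$, as \ref{t:detached} allows. By \eqref{e:triangle} the restriction of $u$ over $U\cap W$ is then of the form $\pi^*\bar u$ with $\bar u\in H^n(U\cap W)$. For $\theta\in H^{N-n}_c(U\cap W)$ we have $u\,\pi^*\theta=\pi^*(\bar u\theta)=0$, since $H^N_c(U\cap W)=0$. Hence also $p(u\cap[X])=0$.

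Fix $c\in C$ and put $E_l:=\varinjlim_{W\ni c}H_{l-n}(U\cap W)$. This vanishes unless $n\leq l\leq N$. We have just seen that $p$ vanishes on $H_*(X|c)$, so there are short exact sequences
\begin{equation}\label{e:short}
0\to E_{l+n+1}\xrightarrow{\partial}E_l\oplus H_l(F|c)\to H_l(X|c)\to0.
\end{equation}
\end{para}

\begin{para}
Let $i\in\{N,N-n\}$ and let $x\in H_i(X_W)$ satisfy $p(x)=0$. Choose a preimage $(z_0,x^{(0)})$ of $x$ and define $(z_j,x^{(j)}):=\partial z_{j-1}$ for $j\geq1$. This produces classes
\[x^{(j)}\in H_{i-j(n+1)}(F_W),\]
only finitely many of which are nonzero.
\end{para}

\begin{lemma}\label{l:chain}
Let $c\in C\cap W$. If $c\notin|x|$, all $x^{(j)}$ have zero germ at $c$. If $c\in|x|$, exactly one of them has nonzero germ, and this germ spans
\[\bigoplus_{l\equiv i\bmod n+1}H_l(F|c).\]
For $l$ congruent to neither $N$ nor $N-n$ we have $H_l(F|c)=0$.
\end{lemma}

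\begin{proof}
Put $M_l:=E_l\oplus H_l(F|c)$. The space $H_l(X|c)$ is one-dimensional for $l\in\{N,N-n\}$ and zero otherwise. These two degrees are distinct modulo $n+1$. Descending induction with \eqref{e:short} proves the last claim. It also shows that $M_l=0$ for $l>i$ with $l\equiv i$, and so $M_i\sira H_i(X|c)$. This settles the case $c\notin|x|$.

Let $c\in|x|$. Then $M_i$ is one-dimensional and spanned by the germ of $(z_0,x^{(0)})$. For $l<i$ with $l\equiv i$ we have $\partial\colon E_{l+n+1}\sira M_l$. Suppose that $M_l$, $l=i-j(n+1)$, is one-dimensional and spanned by the germ of $(z_j,x^{(j)})$. If $M_l=E_l$, the same holds for $j+1$. Otherwise $M_l=H_l(F|c)$, and all later terms vanish. The second alternative must occur at some point, because $E_l=0$ for $l<n$.
\end{proof}

\begin{para}\label{alphabeta}
We apply \ref{l:chain} to $[X]$ and to $u\cap[X]$, where $u$ is a generator at $c$. It shows that $H_*(F|c)$ has a basis of two elements, in degrees
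\[N-\alpha(n+1)\qquad\text{and}\qquad N-n-\beta(n+1),\]
for uniquely determined integers $\alpha=\alpha(c)\geq0$ and $\beta=\beta(c)\geq0$. They are the germs of
\[f:=[X]^{(\alpha)}\qquad\text{and}\qquad g:=(u\cap[X])^{(\beta)}.\]
We note three consequences.
\begin{enumerate}
\item The sets $C_a:=\{c\in C\mid\alpha(c)=a\}$ are the supports of the global classes $[X]^{(a)}$. So they form a finite partition of $C$ into closed sets.
\item In the same way $\beta$ is locally constant on $|u|$. Moreover $|g|\subset|u|$.
\item We have $\alpha\geq1$. Otherwise $E_N=0$, and near $c$ the class $[X]$ comes from $F$. It then vanishes at the nearby regular points, which exist by \ref{dense}. But $[X]$ has support $B$.
\end{enumerate}
\end{para}

\begin{lemma}\label{l:large}
If $\beta\geq\alpha$ at $c$, then $\beta=\alpha$, and $u\cap f=g$ in $H_*(F|c)$.
\end{lemma}

\begin{proof}
Let $A$, $I$, $J$, $L$ be the colimits over $W\ni c$ of
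\[H^*(X_W),\qquad H^*(X_W,X_{U\cap W}),\qquad H^*(X_{U\cap W}),\qquad H^*(U\cap W).\]
Then $A$ has basis $1,u$. By \ref{PD} the space $I$ is two-dimensional and sits in degrees $\alpha(n+1)$ and $\beta(n+1)+n$. Both exceed $n$. So the sequence of the pair shows that $A$ embeds in $J$ and that $(J/A)^q\cong I^{q+1}$. In particular $\dim J=4$.

The Gysin sequence \eqref{e:gysin} shows by induction on the degree that each $L^q$ is finite-dimensional, and $L^q=0$ for large $q$ by \ref{p:dim}(c) and \ref{r:dim}. Hence the kernel and the cokernel of $e\colon L\to L$ have the same dimension. By \eqref{e:gysin} both have dimension two. The image of $L$ in $J$ contains $1$ and $u=\pi^*\bar u$, so it equals $A$. It follows that $L$ is spanned by the elements $e^j$ and $\bar ue^j$, whose degrees are all distinct, and that
\[I^{q+1}\cong(J/A)^q\cong(\ker e)^{q-n}.\]
Under these isomorphisms multiplication by $u$ becomes multiplication by $\bar u$.

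Comparing degrees, we find that $\ker e$ has basis $e^{\alpha-1}$, $\bar ue^{\beta-1}$. Thus $e^\alpha=0$ and $\bar ue^{\beta-1}\neq0$. This forces $\beta=\alpha$, and then $\bar u$ maps the first basis element to the second.
\end{proof}

\begin{lemma}\label{l:small}
If $\beta<\alpha$ at $c$, then $n=1$ and $\beta=\alpha-1$, and $u\cap g=f$ in $H_*(F|c)$.
\end{lemma}

\begin{proof}
Suppose first that $\beta(c)$ is the minimum of $\beta$ on $C_\alpha$. Put
\[d:=N-n-\beta(n+1)>N-\alpha(n+1).\]
The family over $C_\alpha$ has homological dimension $\leq d$. Since $|g|\subset|u|$, Lemma~\ref{l:cap} shows that $u\cap g$ has nonzero germ at $c$. This germ can only be that of $f$. So $d-n=N-\alpha(n+1)$, which means $(\alpha-\beta)(n+1)=2n$. Hence $n=1$ and $\beta=\alpha-1$.

It follows that $\beta\geq\alpha-1$ on $C_\alpha$. Therefore every point with $\beta<\alpha$ realizes the minimum, and the argument applies to it.
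\end{proof}

\begin{proof}[Proof of \ref{t:duality}]
By \ref{alphabeta} it suffices to consider the family over one set $C_a$, where $a\geq1$. Put $m:=N-a(n+1)$, and let $D\subset C_a$ be the set of points with $\beta<a$. If $D$ is empty, \ref{l:large} shows that $f$ makes the family a Poincar\'e family of dimension $m$. By \ref{l:small} this is always the case for $n\geq2$.

Let $n=1$. The family over $C_a$ has homological dimension $\leq m+1$, and $D$ is the set of points with nonzero local homology in degree $m+1$. We show that $D$ is open and closed in $C_a$.

Near a point of $D$ we have $u\cap g=f$ by \ref{l:small}. As $f$ has support $C_a$, the class $g$ has nonzero germ at all nearby points of $C_a$. Hence $D$ is open. Since the stalks are one-dimensional over $\F$, the local classes $g$ glue by \ref{p:dim}(a) to a class $s\in H_{m+1}(X_D)$ with support $D$.

Let $u$ be a generator at a point of $C_a\setminus D$. By \ref{alphabeta}(b) its support misses $D$ once we shrink its domain. So $D$ is detached in $C_a$, and by \ref{l:extend} the class $s$ extends to a class with support $\overline D$. Any class of degree $m+1$ has support in $D$. Hence $D$ is closed.

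By \ref{l:large} the class $f$ gives a Poincar\'e family of dimension $m$ over $C_a\setminus D$. By \ref{l:small} the class $s$ gives one of dimension $m+1<N$ over $D$.
\end{proof}

\section{Decompositions of manifolds}

\begin{para}
For a space $Y$ with $\dim H^*_c(Y)<\infty$ we put
\[P(Y):=\sum_i\dim H^i_c(Y)\,t^i\ \in\ \mathbb Z[t]/(t^{n+1}-1).\]
An element of this ring is called \textbf{effective} if its coefficients in the basis $1,t,\dots,t^n$ are nonnegative.
\end{para}

\begin{theorem}[\textbf{Betti numbers}]\label{t:betti}
Let $\pi\colon X\to B$ be a finite disjoint union of Poincar\'e families with $\dim H^*_c(X)<\infty$. Then $\dim H^*_c(F)<\infty$, and there are effective elements $Q$ and $Q'$ with
\[P(X)=P(F)+(1+t^n)Q=(1+t^n)Q'.\]
\end{theorem}

\begin{proof}
Let $x_i$, $y_i$, $v_i$ be the dimensions of $H^i_c$ of $X$, $F$, $U$. The Smith sequence \ref{p:smith} gives $v_{i-n}+y_i\leq x_i+v_{i+1}$. Since $v_i=0$ for large $i$ by \ref{p:dim}(c), descending induction shows that all these numbers are finite. Let $r_i$ be the rank of $H^i_c(U)\to H^i_c(X)$. Exactness gives
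\[x_i=r_i+(v_{i-n}+y_i)-(v_{i+1}-r_{i+1}).\]
Multiply by $t^i$ and sum. As $t^{-1}=t^n$, the terms involving the $v_i$ cancel, and we get the first equality with $Q=\sum r_it^i$. By \ref{t:duality} the family $F\to C$ satisfies the hypotheses of the theorem, and the largest dimension of its pieces is smaller. The second equality follows by induction.
\end{proof}

\begin{corollary}[\textbf{Euclidean spaces}]\label{c:euclid}
A manifold whose total mod~$2$ Betti number is finite and odd has no upper semicontinuous decomposition into compact sets with the cohomology of $S^n$. This applies to every contractible manifold, in particular to $\R^N$.
\end{corollary}

\begin{proof}
Evaluating \ref{t:betti} at $t=1$ shows that $\dim H^*_c(X)$ is even. By Poincar\'e duality it equals $\dim H^*(X)$.
\end{proof}

\begin{corollary}[\textbf{Euler characteristics}]\label{c:euler}
Let a closed manifold have an upper semicontinuous decomposition into compact sets with the cohomology of $S^n$. Then its Euler characteristic is even, and it is zero if $n$ is odd.
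\end{corollary}

\begin{proof}
Evaluate \ref{t:betti} at $t=1$, and for odd $n$ at $t=-1$.
\end{proof}

\begin{para}\label{telescope}
Manifolds cannot be replaced by polyhedra in \ref{c:euclid}. The mapping telescope of a sequence of constant maps $S^n\to S^n\to\cdots$ is contractible, and it maps properly onto $[0,\infty)$ with all fibers $S^n$. Its singular points are the positive integers, and its regular set is not detached.
\end{para}

\begin{theorem}[\textbf{Spheres}]\label{t:spheres}
The following are equivalent:
\begin{enumerate}
\item $S^N$ has an upper semicontinuous decomposition into round $n$-spheres.
\item $S^N$ has an upper semicontinuous decomposition into compact sets with the cohomology of $S^n$.
\item $n+1$ divides $N+1$.
\end{enumerate}
\end{theorem}

\begin{para}
The construction proving that (c) implies (a) is an elementary iterated join, and we claim no novelty for it.
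\end{para}

\begin{proof}
Clearly (a) implies (b). Assume (b), so that $P(X)=1+t^N$ for $X=S^N$. If $C\neq\emptyset$, the compact space $F$ has $P(F)\neq0$. Evaluating \ref{t:betti} at $t=1$ then gives $Q=0$, so $P(F)=1+t^N$. We replace $X$ by $F$ and repeat. By \ref{t:duality} we arrive after finitely many steps at a nonempty compact family $Y\to Z$ without singular points and with $P(Y)=1+t^N$.

The Gysin sequence \eqref{e:gysin} and \ref{p:dim}(c) show that $H^*(Z)$ is finite-dimensional. Hence the kernel and the cokernel of $e$ on $H^*(Z)$ have equal dimension, which must be one. So $H^*(Z)$ is spanned by the powers of $e$, and the kernel is spanned by some $e^j$. The cohomology of $Y$ therefore sits in degrees $0$ and $j(n+1)+n$. Thus $t^N=t^n$, which is (c).

Assume (c) and view $S^N$ as the unit sphere in $(\R^{n+1})^r$. For $v=(v_1,\dots,v_r)\in S^N$ let $i(v)$ be the least index with $v_i\neq0$. Declare $v\sim w$ if $v_j=w_j$ for all $j\neq i(v)$. Then $|w_{i(v)}|=|v_{i(v)}|$, so this is an equivalence relation whose classes are round $n$-spheres.

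Consider a sequence of equivalent pairs converging to $(v,w)$. After passing to a subsequence they all have the same index $i$. If $v_i\neq0$, then $v\sim w$. If $v_i=0$, then $v=w$. So the relation is closed in $S^N\times S^N$, and the decomposition is upper semicontinuous.
\end{proof}

\section{Reminders from sheaf theory}\label{s:reminders}

\begin{para}[\textbf{Proper base change}]\label{r:bc}
For a separated proper map $\pi\colon X\to B$ the functor $\mathrm R\pi_*$ on bounded below complexes commutes with arbitrary base change \cite[4.4, 5.10]{SS}. For $\cA=\mathrm R\pi_*\F_X$, a point $b$ and a locally closed set $S$ this gives
\[\mathcal H^q(\cA)_b=\varinjlim_{W\ni b}H^q(X_W)\cong H^q(\pi^{-1}(b)),\qquad H^q_c(S;\cA)\cong H^q_c(X_S).\]
\end{para}

\begin{para}[\textbf{Cohomological dimension}]\label{r:dim}
A space has cohomological dimension $\leq d$ if $H^i_c(V)=0$ for all open sets $V$ and all $i>d$. For the spaces considered here this implies $H^i(V)=0$ for $i>d$ as well. A countable union of closed subspaces of cohomological dimension $\leq d$ has cohomological dimension $\leq d$. See \cite[II.16]{Br}.
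\end{para}

\begin{para}[\textbf{Verdier duality}]\label{r:duality}
A space $X$ of finite cohomological dimension has a dualizing complex $\omega_X$ over $\F$, see \cite[Ch.~III]{KS} and \cite[7.7]{SS}. Let $\pi\colon X\to B$ be proper and put $\cD:=\mathrm R\pi_*\omega_X$. For $W\subset B$ open and $S\subset W$ closed there are natural isomorphisms
\[H^{-i}(W;\cD)\cong H_i(X_W),\qquad H^{-i}_S(W;\cD)\cong H_i(X_S).\]
A class $s\in H_d(X)$ is a morphism $\F_X\to\omega_X[-d]$, and so it induces a morphism $\cA\to\cD[-d]$. On cohomology over $W$, with or without supports in $S$, this morphism is $H^*(X_W)$-linear. Without supports it is the cap product $u\mapsto u\cap s$, characterized by $\langle y,u\cap s\rangle=\langle uy,s\rangle$ for $y\in H^*_c(X_W)$. If $X$ is an $N$-manifold, its fundamental class is an isomorphism $\F_X\sira\omega_X[-N]$.
\end{para}

\end{document}
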